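\documentclass[11pt, reqno, a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lk}{\overline{\kappa}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\overline{\mathcal{P}}}

\title[Symplectic log Kodaira dimension and K\"ahler pairs]{Symplectic log Kodaira dimension and the classification of divisors not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

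\begin{document}

\begin{abstract}
We define a log Kodaira dimension for every normal crossing symplectic divisor $D$ in a closed symplectic $4$-manifold. The definition uses a Zariski decomposition of the adjoint class which depends only on homological data. The result is invariant under deformations and blowups, and for K\"ahler pairs it equals Iitaka's logarithmic Kodaira dimension. We then carry the classification of open algebraic surfaces over to the symplectic category. The main theorem says that a connected divisor supporting a class of positive square is deformation equivalent to a K\"ahler one unless it is of log general type. The geometric input is a criterion of independent interest: a pair is K\"ahler up to deformation as soon as some symplectic sphere of square zero meets $D$ at most three times. The number three is sharp. As an application, every singular symplectic curve in $\CC\PP^2$ which is not of log general type is topologically equivalent to an algebraic curve.
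\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kodaira dimension of a closed symplectic $4$-manifold $(X,\omega)$ is read off from the signs of $[\omega]\cdot K$ and $K^2$ on a minimal model, where $K$ is the symplectic canonical class \cite{Li06}. By the work of McDuff, Taubes, Liu and Ohta--Ono \cite{McD90,Ta,Liu,OO}, the manifolds of dimension $-\infty$ are the rational and ruled ones, and these are K\"ahler after a deformation. Each of the other three classes contains non-K\"ahler manifolds.

Open algebraic surfaces have a parallel classification. Write such a surface as $X\setminus D$, with $D$ a simple normal crossing divisor in a projective surface $X$. Its log Kodaira dimension $\lk$ is the Iitaka dimension of the {\bf adjoint class} $K+D$. A smooth affine surface is fibered by affine lines if $\lk=-\infty$, and by copies of $\CC^*$ if $\lk=1$. If $\lk=0$, its minimal model belongs to a short list. These results are due to Fujita, Kawamata, Miyanishi and Sugie \cite{Fj79,Ka,Fj82,Mi}. The symplectic objects to be compared with these surfaces are the following.

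\begin{definition}
A {\bf symplectic divisor} $D\subseteq(X,\omega)$ is a finite, possibly empty, union of closed connected embedded symplectic surfaces $D_i$, whose only singularities are positive transverse double points. We call $(X,\omega,D)$ a {\bf pair}. It is a {\bf K\"ahler pair} if the $D_i$ are holomorphic for some complex structure compatible with $\omega$. A {\bf deformation} of the pair is a path of symplectic forms for which $D$ remains a symplectic divisor. A pair is {\bf deformation K\"ahler} if it can be deformed to a K\"ahler pair.
\end{definition}

So far the symplectic theory has been developed under numerical hypotheses. Li--Zhang \cite{LZ11} defined a relative Kodaira dimension when $D$ is smooth and has no spherical component. For divisors with crossings, there are two structure theorems.

\begin{theorem}\label{thm:known}
Let $D$ be a non-empty connected symplectic divisor.
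\begin{enumerate}
\item \textup{(Li--Ning \cite[Theorems 1.7 and 1.8]{LN})} If $[\omega]\cdot(K+[D])<0$, then the pair is symplectic affine-ruled and deformation K\"ahler.
\item \textup{(Li--Mak \cite{LM16}, \cite[Theorem 1.3]{LM18})} If $K+[D]=0$, then the pair is deformation K\"ahler.
\end{enumerate}
\end{theorem}

Affine-ruledness means that an open dense subset of $X\setminus D$ is a product whose fibers are symplectic planes of equal area. Neither hypothesis above is stable under birational changes, and neither describes a whole Kodaira class. This leaves the following problem, whose first half is raised in \cite[Section 1.3]{LN} and \cite[Question 5.3]{Li15}.

\begin{question}
Is there a log Kodaira dimension for all pairs which agrees with Iitaka's in the K\"ahler case? How much of the algebraic classification holds for it?
\end{question}

\subsection{Symplectic log Kodaira dimension}

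An {\bf exceptional class} is the class of an embedded symplectic sphere of square $-1$. Let $\cN(D)$ be the set consisting of the classes $[D_i]$, together with the exceptional classes $E$ such that $E\cdot[D_i]\geq0$ for all $i$.

\begin{definition}\label{def:zariski}
A {\bf Zariski decomposition} of $(X,\omega,D)$ is an identity
\[K+[D]=P+N\quad\text{in }H^2(X;\QQ)\]
with the following properties.
\begin{enumerate}
\item $N=\sum n_aC_a$ with $n_a>0$ and $C_a\in\cN(D)$, the matrix $(C_a\cdot C_b)$ is negative definite, and $P\cdot C_a=0$ for all $a$.
\item $P\cdot C\geq0$ for all $C\in\cN(D)$.
\item $P^2\geq0$ and $[\omega]\cdot P\geq0$.
\end{enumerate}
The {\bf symplectic log Kodaira dimension} of the pair is
\[\lk^s=\begin{cases}-\infty&\text{if there is no Zariski decomposition,}\\0&\text{if }P=0,\\1&\text{if }P\neq0\text{ and }P^2=0,\\2&\text{if }P^2>0.\end{cases}\]
Pairs with $\lk^s=2$ are of {\bf log general type}.
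\end{definition}

\begin{theorem}\label{thm:dimension}
Let $(X,\omega,D)$ be any pair.
\begin{enumerate}
\item There is at most one Zariski decomposition.
\item $\lk^s$ and $P^2$ are invariant under deformations and blowups of the pair.
\item $\lk^s=-\infty$ if and only if $\omega$ can be deformed, as part of the pair, to a form $\omega'$ with $[\omega']\cdot(K+[D])<0$.
\item For a K\"ahler pair, $\lk^s$ equals the Iitaka dimension of $K+D$.
\end{enumerate}
\end{theorem}

Our definition extends both the absolute one and that of Li--Zhang (Remark \ref{rmk:LZ}). Hence (4) answers \cite[Question 5.3]{Li15}.

\subsection{Rulings and K\"ahler pairs}

A {\bf ruling} of a pair is an embedded symplectic sphere $S\not\subseteq D$ of square zero such that $D\cup S$ is a symplectic divisor. Its {\bf height} is $[D]\cdot[S]$. We call $D$ {\bf big} if some linear combination of its components has positive square. This holds for the boundary of any affine surface, and for the resolution of any curve in $\CC\PP^2$. Our main result is the following.

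\begin{theorem}\label{thm:main}
Let $D\subseteq(X,\omega)$ be a connected big symplectic divisor which is not of log general type. Then $(X,\omega,D)$ is deformation K\"ahler. More precisely:
\begin{itemize}
\item if $\lk^s=-\infty$, the pair is symplectic affine-ruled after a deformation;
\item if $\lk^s=0$, the pair comes from one of the three kinds of models in Theorem \ref{thm:zero};
\item if $\lk^s=1$, the pair has a ruling of height $2$.
\end{itemize}
\end{theorem}

In particular, the complement of such a divisor is diffeomorphic to a quasi-projective surface. In contrast with the closed case, non-K\"ahler behavior begins only in general type. The theorem fails in log general type, and it fails for both $\lk^s=0$ and $\lk^s=1$ if bigness is dropped (Section \ref{sec:examples}). The complex structures come from the next result, which also applies to disconnected divisors and to divisors of log general type.

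\begin{theorem}\label{thm:height}
A pair with a ruling of height at most $3$ is deformation K\"ahler. There is a connected big divisor with a ruling of height $4$ which is not deformation K\"ahler.
\end{theorem}

Golla--Starkston \cite{GS} consider symplectic curves in $\CC\PP^2$ whose singularities are modeled on those of complex curves. They ask whether the rational cuspidal ones are all algebraic up to isotopy, and prove this in degree at most $5$. Define $\lk^s$ of such a curve by means of its total transform in a normal crossing resolution.

\begin{corollary}\label{cor:plane}
Let $C\subseteq\CC\PP^2$ be a singular symplectic curve of degree $d$, possibly reducible. Suppose that $C$ is not of log general type, or that it has a singular point of multiplicity at least $d-2$. Then a homeomorphism of $\CC\PP^2$ carries $C$ onto an algebraic curve with the same degree and the same singularity types.
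\end{corollary}

\subsection{Strategy and relation to earlier work}

We construct the Zariski decomposition by Fujita's procedure \cite{Fj79}, applied to $J$-holomorphic curves. Taubes--Seiberg--Witten theory takes the place of Riemann--Roch. When $\lk^s=1$, the class $P$ is itself a multiple of a fiber class. When $\lk^s=0$, we follow the peeling method of open surface theory \cite{Fj82,Mi}, with Zhang's cone theorem \cite{Zh17} in place of Mori's. This leads to a log Calabi--Yau pair or to a ruling of height at most $3$. A sphere with at most three marked points has no moduli, so along such a ruling the complex structures of the fibers fit together to an integrable structure. Fibered almost complex structures were used for isotopy problems by Siebert--Tian \cite{ST}, and the symplectic forms along our deformation come from Thurston's construction.

McLean \cite{McL} proved the symplectic invariance of $\lk$ for acyclic affine surfaces. His result starts from algebraic varieties, whereas here no complex structure is given. Certain disconnected divisors with negative adjoint area are studied in \cite{LN26}.

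We do not prove that the original form $\omega$ is K\"ahler, which \cite[Question 1.11]{LN} asks under the hypothesis of Theorem \ref{thm:known}(1). Without a numerical hypothesis this can fail even when $\lk^s=-\infty$, by the example of Cascini--Panov \cite{CP}. We also do not classify disconnected divisors with $\lk^s\leq0$.

\section{Symplectic divisors in dimension 4}

\subsection{Operations on symplectic divisors}

In \cite{LN} the crossings of $D$ are required to be $\omega$-orthogonal. This can be arranged by a deformation, also in families \cite[Lemma 2.3]{Go}, \cite{TMZ}. It does not affect deformation classes, and we assume it when convenient.

We use the four types of blowup from \cite[Section 2.1]{LN}. A {\bf toric} blowup is centered at a double point of $D$, and a {\bf half-toric} one at a smooth point. In both cases the new divisor is the total transform. A {\bf non-toric} blowup is centered at a smooth point, and the new divisor is the proper transform. An {\bf exterior} blowup is centered off $D$, and its exceptional sphere may or may not be added to the divisor.

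\begin{lemma}\label{lem:operations}
The property of being deformation K\"ahler is preserved by
\begin{enumerate}
\item deleting components of $D$;
\item blowups of all four types;
\item toric and half-toric blowdowns.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is clear, and (2) is \cite[Proposition 6.9]{LN}. For (3), take a deformation $\tilde\omega_t$ of the blown-up pair $(\tilde X,\tilde D)$ which ends at a K\"ahler form. At that end the exceptional component $E$ is a holomorphic $(-1)$-curve. Contract it to obtain a normal crossing divisor $D_Y$ in a K\"ahler surface $Y$. Choose a K\"ahler form $\omega_Y$ which is flat near the image of $E$, in coordinates where $D_Y$ is a union of axes \cite[Lemma 6.3]{LN}. A small symplectic blowup of $\omega_Y$ is a K\"ahler form on the complex surface $\tilde X$, and we prolong $\tilde\omega_t$ by the segment leading to it.

Make the crossings orthogonal along the whole path. The symplectic neighborhood theorem then identifies a neighborhood of $E$, together with the components meeting $E$, with the standard toric model, smoothly in $t$ (see \cite[Proposition 3.5]{Sy}). Blowing down in this family deforms the original pair to $(Y,\omega_Y,D_Y)$.
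\end{proof}

Let $\cJ(D)$ be the space of $\omega$-tame almost complex structures making every $D_i$ holomorphic. We call $J\in\cJ(D)$ {\bf adapted} if it is integrable near $D$. Adapted structures exist \cite{MO}. A {\bf curve} always means an irreducible $J$-holomorphic subvariety. The following is the usual perturbation of singularities, followed by smoothing of self-intersections; see \cite{McD94} and \cite[Proposition 3.3]{LU}.

\begin{lemma}\label{lem:perturb}
Let $J\in\cJ(D)$, and let $C_1,\dots,C_r$ be distinct curves not contained in $D$. Then there are embedded symplectic surfaces $C_j'$, homologous to $C_j$, such that $D\cup C_1'\cup\dots\cup C_r'$ is a symplectic divisor. If $C_j$ is an embedded sphere, so is $C_j'$.
\end{lemma}

\subsection{$J$-holomorphic curves and Taubes--Seiberg--Witten theory}

A class is {\bf $J$-effective} if it is a non-negative rational combination of curves, and {\bf $J$-nef} if it pairs non-negatively with every curve. From now on the word {\bf ruled} includes rational manifolds. A ruled manifold has $b_2^+=1$, and we write $\cP$ for the set of classes $A$ with $A^2\geq0$ and $[\omega]\cdot A\geq0$. The light cone lemma says that classes in $\cP$ pair non-negatively. It also says that the orthogonal complement of a non-zero $A\in\cP$ is negative semi-definite, and that its null vectors are proportional to $A$.

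The following facts hold for every tame $J$.

\begin{itemize}
\item[(F1)] Distinct curves pair non-negatively. A curve satisfies $C^2+K\cdot C\geq-2$, with equality exactly for embedded spheres. Thus a curve with $C^2<0$ and $K\cdot C<0$ is an exceptional sphere.
\item[(F2)] Every exceptional class is a non-negative combination of rational curves. Distinct exceptional classes pair non-negatively, and the set of exceptional classes is deformation invariant. Hence distinct elements of $\cN(D)$ pair non-negatively, and all are $J$-effective for $J\in\cJ(D)$.
\item[(F3)] If $X$ is not ruled, then $K$ is $J$-effective \cite{Ta,LL01}; see \cite[Section 2]{Zh17}.
\item[(F4)] Let $X$ be ruled and $A$ an integral class with $I=A^2-K\cdot A\geq0$. If $X$ is irrational, assume that $A$ pairs non-negatively with the fiber class. If $K-A$ is not $J$-effective, then a subvariety in class $A$ passes through any $I/2$ points \cite{Ta,LL95}. In particular the rational classes in the interior of $\cP$ are $J$-effective, so $J$-nef classes lie in $\cP$.
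\item[(F5)] The class of a curve with $K\cdot C<0$ has non-zero Seiberg--Witten invariant \cite[Section 2]{Zh17}. It is therefore effective for every tame almost complex structure.
\item[(F6)] (Zhang's cone theorem \cite[Theorem 1.1]{Zh17}.) If $b_2(X)\geq3$, then every $K$-negative extremal ray of the closed cone spanned by the curves is spanned by an exceptional sphere.
\end{itemize}

We call $J\in\cJ(D)$ {\bf generic} if every curve not contained in $D$ has non-negative index. Such structures are dense in $\cJ(D)$, because these curves have injective points off $D$. For generic $J$, a rational curve not contained in $D$ has $K\cdot C<0$. A curve of negative square not contained in $D$ is an exceptional sphere, and its class belongs to $\cN(D)$.

\subsection{Nef classes of square zero}

\begin{lemma}\label{lem:nefnull}
Let $J\in\cJ(D)$, and let $A$ be a $J$-nef rational class with $A^2=0$ and $K\cdot A<0$. Then the primitive integral class $F$ on the ray of $A$ is represented by an embedded $J$-holomorphic sphere. It is also the class of a ruling of the pair.
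\end{lemma}

\begin{proof}
By (F3), $X$ is ruled, so $F\in\cP$. The number $F^2-K\cdot F$ is even and positive. The class $K-F$ is not effective, since it pairs negatively with $F$. By (F4), a subvariety in class $F$ passes through every point. Its components are orthogonal to $F$, so each has negative square or is a positive multiple of $F$.

The curves of negative square orthogonal to $F$ give distinct non-zero vectors with non-negative pairings in the negative definite space $F^\perp/\RR F$. There are thus finitely many of them. Through a point lying on none of them passes a curve in a class $mF$. Comparing areas gives $m=1$. By (F1), $K\cdot F=-2$ and the curve is an embedded sphere. All but finitely many of these spheres are not contained in $D$, so Lemma \ref{lem:perturb} gives a ruling.
\end{proof}

We recall the structure of the resulting fibration from \cite[Theorem 1.5]{LZ15} and \cite{Zh21}; see also \cite[Sections 4 and 5]{LN}. Suppose that $F$ is represented by an embedded $J$-holomorphic sphere of square zero. Then each point of $X$ lies on exactly one subvariety in class $F$. These subvarieties are the fibers of a continuous map $\pi:X\to\Sigma$ onto a closed surface of genus $b_1(X)/2$. Finitely many fibers are reducible, and these are trees of embedded spheres. Away from them $\pi$ is a smooth $S^2$-bundle.

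A curve not contained in a fiber is called {\bf horizontal}. By positivity of intersections, $\pi$ is open and finite-to-one on a horizontal curve, so it is a branched covering. An embedded horizontal curve is therefore transverse to all but finitely many fibers.

\section{Zariski decomposition of the adjoint class}

\subsection{Existence and uniqueness}

The next two lemmas use only that distinct curves pair non-negatively.

\begin{lemma}\label{lem:algorithm}
Let $J$ be tame and $Z\in H^2(X;\QQ)$. One of the following holds.
\begin{itemize}
\item[(a)] Some $J$-nef and $J$-effective class $M$ satisfies $Z\cdot M<0$.
\item[(b)] $Z=P+N$, where $P$ is $J$-nef, and $N$ is a positive combination of curves which are orthogonal to $P$ and have negative definite intersection matrix.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S$ be a negative definite set of curves. Write $Z=Z_S+N_S$, with $Z_S$ orthogonal to $S$ and $N_S$ in the span of $S$. Suppose that all coefficients of $N_S$ are positive, as holds for $S=\emptyset$. If $Z_S$ is nef, we have (b).

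Otherwise choose a curve $C$ with $Z_S\cdot C<0$, and let $C_S$ be its projection to $S^\perp$. The inverse of the intersection matrix of $S$ has non-positive entries, so $C_S-C$ is a non-negative combination of $S$. If $C_S^2\geq0$, then $C_S$ is nef and $Z\cdot C_S=Z_S\cdot C<0$, which gives (a). If $C_S^2<0$, then $S\cup\{C\}$ is negative definite, and
\[N_{S\cup\{C\}}=N_S+\frac{Z_S\cdot C}{C_S^2}\,C_S\]
again has positive coefficients. The process stops because $|S|\leq b_2^-(X)$.
\end{proof}

\begin{lemma}\label{lem:minimal}
In case (b), suppose that $Z=A+B$, where $B$ is a non-negative combination of curves and $A$ pairs non-negatively with the components of $N$. Then $B\geq N$ coefficientwise. The same holds for a Zariski decomposition of a pair, with curves replaced by elements of $\cN(D)$.
\end{lemma}

\begin{proof}
Write $N-B=N_1-B_1$, where $N_1,B_1\geq0$ have no common component. Then
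\[N_1^2\geq(N_1-B_1)\cdot N_1=(A-P)\cdot N_1\geq0.\]
Negative definiteness gives $N_1=0$.
\end{proof}

Applying this lemma in both directions proves Theorem \ref{thm:dimension}(1). Note that condition (3) of Definition \ref{def:zariski} is not used.

\begin{proposition}\label{prop:dichotomy}
Let $J\in\cJ(D)$ and $Z=K+[D]$. If (a) holds, then $X$ is ruled and $\lk^s=-\infty$. If (b) holds and $J$ is generic, then $Z=P+N$ is the Zariski decomposition of the pair.
\end{proposition}

\begin{proof}
In case (a), $Z$ is not effective, so $X$ is ruled by (F3) and $M\in\cP$. For a Zariski decomposition we would have $M\cdot P\geq0$ by the light cone lemma, and $M\cdot N\geq0$ by (F2). So none exists.

In case (b), genericity places the components of $N$ in $\cN(D)$. Condition (2) of Definition \ref{def:zariski} follows from (F2). If $X$ is ruled, condition (3) follows from (F4). Otherwise $Z$ is effective, and Lemma \ref{lem:minimal} with $A=0$ shows that $P$ is effective. Being also nef, it satisfies (3).
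\end{proof}

\subsection{Deformations and blowups}

\begin{proof}[Proof of Theorem \ref{thm:dimension}(2) and (3)]
A deformation changes neither $K$ nor $\cN(D)$. If $X$ is ruled, it does not change $\cP$ either. If $X$ is not ruled, a Zariski decomposition exists for every form, and is determined by conditions (1) and (2). This proves deformation invariance.

A Zariski decomposition forces $[\omega]\cdot(K+[D])\geq0$, which gives one direction of (3). Conversely, let $\lk^s=-\infty$ and take a generic $J$. By Proposition \ref{prop:dichotomy}, $X$ is ruled and there is a nef effective class $M$ with $(K+[D])\cdot M<0$. Add to $M$ a small multiple of a rational taming class, which is effective by (F4), and clear denominators. We may then assume that $M$ is an integral effective divisor which is positive on every curve.

By Lemma \ref{lem:perturb}, the class $M$ is represented by an effective divisor supported in a symplectic divisor $\hat D\supseteq D$. It has positive degree on each component of $\hat D$. Choose an adapted $\hat J\in\cJ(\hat D)$, and let $s$ be the canonical section of the holomorphic line bundle $\mathcal O(M)$ near $\hat D$. This bundle is ample on the compact curve $\hat D$. It therefore has a metric $h$ with positive curvature form $\Theta$ on a neighborhood of $\hat D$; compare \cite[Proposition 3.3]{DP}.

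Put $u=\log|s|_h$, and normalize $dd^c$ so that $dd^cu=-\Theta$ off the zeros of $s$. Let $\chi$ be a smooth convex function which is constant on $(-\infty,-R-1]$ and equals the identity on $[-R,\infty)$. Then
\[\eta=\Theta+dd^c\chi(u)=(1-\chi'(u))\,\Theta+\chi''(u)\,du\wedge d^cu\]
is closed and semi-positive. For large $R$ it has compact support near $\hat D$, and its extension by zero represents $M$. The forms $\omega+t\eta$ tame $\hat J$ for all $t\geq0$. For large $t$ they are negative on $K+[D]$. This proves (3).

Now let $(\tilde X,\tilde\omega,\tilde D)$ be a blowup with exceptional class $E$. In every case $E\in\cN(\tilde D)$, and
\[\tilde K+[\tilde D]=K+[D]+cE\quad\text{with }c\in\{0,1,2\}.\]
If the original pair has $\lk^s=-\infty$, deform it so that the adjoint class has negative area. A sufficiently small blowup keeps this property, so the new pair has $\lk^s=-\infty$.

Otherwise let $K+[D]=P+N$, where $P$ is nef for a generic $J$. The class $N+cE$ is a non-negative combination of a negative definite subset of $\cN(\tilde D)$, orthogonal to $P$. By the blowup formula for Seiberg--Witten invariants, an exceptional class of $\tilde X$ has the form $A-kE$ with $A$ effective for $J$. So $P$ is non-negative on $\cN(\tilde D)$, and it is also the positive part for the new pair.
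\end{proof}

\begin{rmk}\label{rmk:LZ}
Suppose that $D$ is empty or a disjoint union of surfaces of positive genus, and that no exceptional class is orthogonal to $[D]$. Then $K+[D]$ is non-negative on $\cN(D)$. By Lemma \ref{lem:minimal}, it is the only candidate for $P$. So $\lk^s$ is determined by the signs of $[\omega]\cdot(K+[D])$ and $(K+[D])^2$, exactly as in \cite{Li06,LZ11}. Those definitions extend to non-minimal pairs by exterior blowdowns, which preserve $\lk^s$.
\end{rmk}

\subsection{Comparison with K\"ahler pairs}

The difficulty here is that a complex structure is usually far from generic.

\begin{proof}[Proof of Theorem \ref{thm:dimension}(4)]
Let $J_0$ be the complex structure, and apply Lemma \ref{lem:algorithm} to $J_0$ and $K+[D]$. In case (a), no multiple of $K+D$ has a section, and $\lk^s=-\infty$ by Proposition \ref{prop:dichotomy}.

In case (b), we obtain the holomorphic Zariski decomposition $K+D=P_0+N_0$. By the abundance theorem for log surfaces, $P_0$ is semi-ample; see \cite{Ka,Fj84} for projective surfaces and \cite{Fn} for K\"ahler surfaces. So the Iitaka dimension of $K+D$ is $0$, $1$ or $2$ according as $P_0=0$, $P_0\neq0=P_0^2$ or $P_0^2>0$. It remains to show that the pair has a Zariski decomposition with $P=P_0$.

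We claim that $N_0$ is a non-negative combination of the $[D_i]$ and of exceptional classes. Write $D-N_0=B-G$, where $B$ and $G$ are effective and have no common component. Then $B\leq D$, the divisor $G$ is supported in $N_0$, and $K+B-G=P_0$. If $G\neq0$, some component $C$ of $G$ has $G\cdot C<0$. It follows that $K\cdot C=G\cdot C-B\cdot C<0$, so $C$ is a $(-1)$-curve. If $f$ contracts it, then
\[G=f^*f_*G+mC,\qquad m=-G\cdot C>0.\]
The identity $K+B-G=P_0$ descends, and $f_*G$ is again negative definite and orthogonal to $f_*P_0$. By induction, $G$ is a positive combination of total transforms of successive $(-1)$-curves. These are exceptional classes, as one sees by moving the blown-up points apart. Since $N_0=(D-B)+G$, the claim follows.

Now take a generic $J\in\cJ(D)$. By the claim and (F2), the class $N_0$ is represented by an effective $J$-divisor $\tilde N$, whose components are rational or belong to $D$. If $X$ is ruled then $P_0\in\cP$, so alternative (a) cannot hold for $J$. If $X$ is not ruled it cannot hold either. Hence the pair has a Zariski decomposition $P+N$ with $P$ nef for $J$.

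The components of $N$ lie in $\cN(D)$, so they are $J_0$-effective and pair non-negatively with $P_0$. By Lemma \ref{lem:minimal}, $H=\tilde N-N$ is an effective $J$-divisor. Its class is $P-P_0$. Its components outside $D$ are rational, so they are $K$-negative by genericity. By (F5), the class of $H$ is $J_0$-effective.

Represent $N$ and $H$ by effective holomorphic divisors. By Lemma \ref{lem:minimal}, their sum is at least $N_0$. It has the same class as $N_0$, so it equals $N_0$. Thus $H$ lies in the negative definite span of the components of $N_0$, and $P_0\cdot H=0$. Finally,
\[0\leq P\cdot H=(P_0+H)\cdot H=H^2.\]
Therefore $H=0$ and $P=P_0$.
\end{proof}

\section{Rulings of height at most three}

In this section we prove the first assertion of Theorem \ref{thm:height}. Let $S$ be a ruling with class $F$ and height $k\leq3$. By Lemma \ref{lem:operations}(1), we may add $S$ to $D$. Then $S$ is a fiber for every $J\in\cJ(D)$. We first arrange that all degenerations of the fibration occur inside the divisor.

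\begin{lemma}\label{lem:prepare}
After toric and half-toric blowups, a deformation, and the addition of components, we may assume the following. There is an adapted $J\in\cJ(D)$ such that $D$ is the union of finitely many whole fibers of $\pi:X\to\Sigma$ and a horizontal part $D_h$. All other fibers are irreducible and meet $D_h$ transversely in $k$ points.
\end{lemma}

\begin{proof}
Choose an adapted $J$. Call a fiber special if it is reducible, contains a component or a double point of $D$, or is tangent to $D$. There are finitely many special fibers, say $r$. Let $Z$ be their union. Away from $D$, the set $D\cup Z$ has normal crossings. Near $D$ it is a complex curve, since $J$ is integrable there.

Blow up points of $D$, and of its successive total transforms, until the total transform $\hat D\subseteq\tilde X$ of $D\cup Z$ has normal crossings. The blown-up almost complex structure is tame. Up to deformation, the total transform of $D$ is obtained by toric and half-toric symplectic blowups \cite[Section 2.1]{LN}. The complement of $\hat D$ is a bundle of $k$-punctured spheres over an $r$-punctured surface, so
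\begin{equation}\label{eq:euler}
e(\tilde X\setminus\hat D)=(e(\Sigma)-r)(2-k).
\end{equation}

Make the crossings of $\hat D$ orthogonal, and choose a new structure $J'$ adapted to $\hat D$. The $r$ special fibers are still fibers for $J'$, and the base still has genus $b_1(X)/2$. Any other fiber $Z'$ contains no component of $\hat D$, so $e(Z'\setminus\hat D)\geq2-k$. Equality holds only if $Z'$ is irreducible and meets $\hat D$ in $k$ distinct points, necessarily transversely. By \eqref{eq:euler} and additivity of the Euler characteristic, equality holds for every $Z'$.
\end{proof}

By Lemma \ref{lem:operations}, it suffices to treat the situation of Lemma \ref{lem:prepare}. Call the fibers contained in $D$ special. Let $\Sigma^\circ$ be the complement of their images, and put $X^\circ=\pi^{-1}(\Sigma^\circ)$.

\begin{lemma}\label{lem:integrable}
The surface $\Sigma$ has a smooth structure for which $\pi$ is smooth. It has a complex structure, and $X$ has an integrable complex structure $J_1$, such that
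\begin{enumerate}
\item $\pi$ and the components of $D$ are $J_1$-holomorphic;
\item $J_1=J$ near the special fibers, and on the tangent spaces of all fibers.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a special fiber $J$ is integrable. If the fiber is reducible, its components have negative square. Since $K\cdot F=-2$, one of them is a $(-1)$-curve. Contracting such curves one at a time leaves a smooth rational curve of square zero. A neighborhood of this curve is biholomorphic to $\Delta\times\CC\PP^1$, with $\Delta$ a disc. The pullbacks of the fibers of this product are $J$-holomorphic and lie in class $F$, so they are the fibers of $\pi$.

This gives charts of $\Sigma$ at the special points in which $\pi$ is holomorphic. They are compatible with the smooth structure of $\Sigma^\circ$. Orient $\Sigma^\circ$ by the complex structure which $J$ induces on the normal bundles of the fibers. Extend the charts to a complex structure on $\Sigma$ with this orientation.

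Over $\Sigma^\circ$ we have a smooth family of Riemann spheres, each with $k$ marked points cut out by $D_h$. Since $k\leq3$, all these marked spheres are isomorphic. By smooth dependence of uniformization, $X^\circ$ is associated to a smooth principal bundle $Q\to\Sigma^\circ$. Its structure group is the complex Lie group $G\subseteq\mathrm{PGL}_2(\CC)$ preserving a fixed set of $k$ points. Over punctured discs around the special points, the family and the marked points are holomorphic. So $Q$ has a holomorphic structure there.

Holomorphic structures on a principal $G$-bundle over a Riemann surface are the $(0,1)$-parts of connections, with no integrability condition. They form an affine space. After shrinking the discs, a partition of unity therefore extends the given holomorphic structure to all of $Q$. The associated complex structure $J_1$ on $X^\circ$ makes $\pi$ and $D_h$ holomorphic. It agrees with $J$ on the fibers and near the special fibers, so it extends to $X$.
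\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}, first assertion]
Let $\Omega$ be a positive area form on $\Sigma$, and put $\omega_t=\omega+t\pi^*\Omega$. The fibers are $J$-holomorphic and $\pi$ preserves the normal orientation. Hence $\pi^*\Omega(v,Jv)\geq0$ for every tangent vector $v$. So $\omega_t$ tames $J$ for all $t\geq0$, and is a deformation of the pair.

We claim that $\omega_t$ tames $J_1$ for large $t$. This is clear near the special fibers, where $J_1=J$. On the remaining compact part of $X^\circ$, consider the unit tangent vectors. We have $\omega(v,J_1v)>0$ for vertical $v$, hence on a neighborhood of the vertical vectors. Everywhere $\pi^*\Omega(v,J_1v)\geq0$, and off that neighborhood it has a positive lower bound. This proves the claim.

The complex surface $(X,J_1)$ is ruled over $\Sigma$, so it is projective. The segment from $\omega_t$ to a K\"ahler form consists of forms taming $J_1$, and completes the deformation.
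\end{proof}

\section{Log Kodaira dimension 1}

No connectedness is needed in this case.

\begin{theorem}\label{thm:one}
Let $(X,\omega,D)$ be a pair with $\lk^s=1$. Exactly one of the following holds.
\begin{enumerate}
\item $P\cdot[D]>0$. Then $P$ is a multiple of the class of a ruling of height $2$, and the pair is deformation K\"ahler.
\item $P\cdot[D]=P\cdot K=0$. Then $D$ is not big.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a generic $J$, so that $P$ is $J$-nef. We have $P\cdot(K+[D])=P^2=0$ and $P\cdot[D]\geq0$.

If $P\cdot[D]>0$, then $K\cdot P<0$. By Lemma \ref{lem:nefnull}, $P$ is a multiple of the class $F$ of a ruling. Its height is $[D]\cdot F=-K\cdot F=2$, so Theorem \ref{thm:height} applies.

If $P\cdot[D]=0$, then $P$ is orthogonal to every $D_i$. Suppose that $D$ is big. If $X$ is ruled, this contradicts the light cone lemma. If not, choose a rational combination $V=\sum x_iD_i$ with $V^2>0$. Replacing each $x_i$ by $|x_i|$ does not decrease $V^2$, so we may take $V$ effective. Lemmas \ref{lem:algorithm} and \ref{lem:minimal} then give a nef divisor $G$ with $0\leq G\leq V$ and $G^2\geq V^2>0$.

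By (F3), $K+[D]=\varepsilon G+B$ with $B$ effective, for small $\varepsilon>0$. Lemma \ref{lem:minimal} gives $B\geq N$. Hence
\[P\cdot G=\varepsilon G^2+(B-N)\cdot G>0,\]
although $G$ is supported in $D$. This is a contradiction.
\end{proof}

\section{Log Kodaira dimension 0}

Let $B$ be a union of components of a divisor. A {\bf twig} on $B$ is a chain of spherical components $T_1,\dots,T_\ell$ with $T_i^2\leq-2$, such that $T_1$ meets $B$ once and the chain meets the rest of the divisor nowhere else. Its {\bf determinant} $d\geq2$ is that of the matrix $(-T_i\cdot T_j)$.

\begin{theorem}\label{thm:zero}
Let $D$ be a connected symplectic divisor with $\lk^s=0$, whose intersection matrix is not negative definite. Then $D$ is contained in a divisor obtained by blowups from a pair $(X',\omega',D')$ of one of the following kinds.
\begin{itemize}
\item[(I)] $D'$ is connected and $[D']=-K'$.
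\item[(II)] The pair has a ruling of height $2$.
\item[(III)] $D'$ is a sphere with three twigs, of determinants $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and its components form a basis of $H_2(X';\QQ)$. After toric blowups the pair has a ruling of height $3$.
\end{itemize}
In particular, $(X,\omega,D)$ is deformation K\"ahler.
\end{theorem}

The graphs in (III) are those of Fujita's surfaces $Y\{a,b,c\}$ \cite{Fj82}.

\subsection{Minimal reductions}

Call a pair a {\bf model} if its divisor is the union of a non-empty connected divisor $B$ and of twigs on $B$, and if
\[K+\Delta=0,\qquad\Delta=B+\sum a_TT,\]
for some rational numbers $a_T$, where $T$ runs over the components of the twigs.

\begin{lemma}\label{lem:model}
A divisor as in Theorem \ref{thm:zero} is contained in a divisor obtained from a model by toric, half-toric and exterior blowups.
\end{lemma}

\begin{proof}
We have $K+[D]=N$. For generic $J$, the components of $N$ outside $D$ are exceptional spheres. They are pairwise disjoint because $N$ is negative definite. By Lemma \ref{lem:perturb}, we may add them to $D$ to obtain a symplectic divisor $\hat D$. Blow down those which are disjoint from $D$.

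Put $\Delta=D-N$, so that $K+\Delta=0$. Let $B$ be the sum of the components of $D$ which do not occur in $N$. It is non-empty because $D$ is not negative definite. The coefficients of $\Delta$ equal $1$ on $B$, and are less than $1$ on the support of $N$. Since $D$ is connected, every connected component $R$ of the support of $N$ meets $B$.

Choose a structure adapted to $\hat D$. By Grauert's criterion, $R$ contracts to a point of a normal complex surface. The class $K+\Delta$ is trivial on the components of $R$, and the coefficients of $\Delta$ on $R$ are less than $1$. So the contracted germ, with the image of $B$ as boundary, is purely log terminal.

We now use the classification of such germs \cite[Theorem 4.15]{KM}. On the minimal resolution, the exceptional curves form a possibly empty chain of spheres of square at most $-2$. The boundary is a single smooth branch, meeting this chain transversely at one end. Thus $R$ meets $B$ in exactly one point. Moreover, $R$ arises from a twig, or from a point of $B$, by toric and half-toric blowups. It follows that $B$ is connected. Performing the corresponding symplectic blowdowns preserves the relation $K+\Delta=0$, and produces a model.
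\end{proof}

We now describe the models. Since $K+\Delta$ is orthogonal to the twigs, the coefficients along a twig of determinant $d$ are determined. They lie in $(0,1)$, and the coefficient of $T_1$ is $1-1/d$. In particular $[\omega]\cdot K<0$, so $X$ is ruled \cite{Liu,OO}. Let $B_j$ be a component of $B$, of genus $g_j$, meeting the rest of $B$ in $\nu_j$ points. Adjunction gives
\begin{equation}\label{eq:adjunction}
2g_j-2+\nu_j+\sum_{\text{twigs on }B_j}\Big(1-\frac1d\Big)=0.
\end{equation}
If there are no twigs, the model is of kind (I). Otherwise \eqref{eq:adjunction} leaves two possibilities.
\begin{itemize}
\item {\bf Dihedral type.} $B$ is a chain of $r\geq1$ spheres, and there are four twigs, each a single $(-2)$-sphere. If $r\geq2$, two are attached to each end.
\item {\bf Triangle type.} $B$ is one sphere with three twigs, of determinants $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
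\end{itemize}
In both types, a component of $B$ which carries twigs satisfies
\begin{equation}\label{eq:sum}
\sum_{\text{twigs on }B_j}\frac1d\geq1.
\end{equation}

Fix $J\in\cJ(D)$. Suppose that there is an exceptional sphere outside $D$ which meets $B$ once and misses the twigs, or that an inner component of the chain $B$ has square $-1$. A non-toric or toric blowdown then gives a model of the same type with smaller $b_2$. We may therefore assume that neither occurs, and we call the model {\bf minimal}.

Let $V$ be the orthogonal complement of the twigs, and write $\bar A$ for the projection of a class $A$ to $V$. If $(G_{ij})$ is the inverse of the matrix $(-T_i\cdot T_j)$ of all twig components, then $G_{ij}\geq0$ and
\begin{equation}\label{eq:projection}
\bar A=A+\sum G_{ij}(A\cdot T_i)\,T_j,\qquad\bar A^2=A^2+\sum G_{ij}(A\cdot T_i)(A\cdot T_j).
\end{equation}
In particular $\bar K=-\bar B$, and $\bar K=K+\Gamma$ with $\Gamma$ an effective combination of twig components.

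For $d\in\{2,3,4,6\}$, a twig of determinant $d$ is either {\bf long}, meaning a chain of $d-1$ spheres of square $-2$, or {\bf short}, meaning one sphere of square $-d$ with $d\geq3$. The data are as follows.
\[
\begin{array}{c|c|c|c}
&\text{coefficient of }T_i\text{ in }\Delta&G_{ii}&\text{contribution to }\Gamma^2\\\hline
\text{long}&(d-i)/d&i(d-i)/d&0\\
\text{short}&(d-1)/d&1/d&-(d-2)^2/d
\end{array}
\]

\subsection{Models with $\dim V\geq2$}

\begin{lemma}\label{lem:nonnegative}
In a minimal model with twigs, every $J$-holomorphic exceptional sphere $L$ satisfies $\bar L^2\geq0$.
\end{lemma}

\begin{proof}
If $L\subseteq D$, then by minimality it is a component of $B$ carrying twigs. Since $G_{11}\geq1/d$ for each twig, \eqref{eq:sum} and \eqref{eq:projection} give $\bar L^2\geq0$.

If $L\not\subseteq D$, then $\Delta\cdot L=-K\cdot L=1$. If $L$ met $B$, it would meet $B$ once and miss the twigs, contrary to minimality. So the numbers $e_i=L\cdot T_i$ satisfy $\sum e_ia_{T_i}=1$, and
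\[\bar L^2\geq-1+\sum e_iG_{ii}.\]
If $L$ meets only long twigs, then $G_{ii}\geq a_{T_i}$ gives the claim.

Suppose that $L$ meets a short twig of determinant $d$, whose coefficient is $1-1/d\geq2/3$. It meets this twig once, and the remaining intersections contribute $1/d$ to $\Delta\cdot L$. So $L$ meets a component $T_i$ of coefficient at most $1/d$. This component lies in a long twig, of determinant $d'\geq d$. Then $G_{ii}\geq1-1/d'\geq1-1/d$, and so $\bar L^2\geq-1+1/d+(1-1/d)=0$.
\end{proof}

\begin{proposition}\label{prop:ranktwo}
A minimal model with twigs and $\dim V\geq2$ has a ruling of height $2$.
\end{proposition}

\begin{proof}
Choose a rational class $h$ of a form taming $J$, such that $\bar h$ is not proportional to $\bar K$. This is possible because the taming classes form an open set. Put $A_t=\bar h+t\bar K$. By \eqref{eq:projection},
\[A_t=h+tK+\Gamma_t\qquad(t\geq0),\]
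where $\Gamma_t$ is an effective combination of twig components. The class $A_0$ is nef. Since $\bar K\cdot\bar h=-B\cdot\bar h<0$, the class $A_{t_0}$ is not nef for some $t_0>0$.

Let $0<t\leq t_0$, and let $R$ be an extremal ray of the closed cone of curves with $A_t\cdot R<0$. An extremal ray which is negative on a curve is spanned by that curve, and $A_t$ vanishes on the twigs. Hence $\Gamma_t\cdot R\geq0$, and so $(h+tK)\cdot R<0$. There are at least three disjoint twigs, so $b_2(X)\geq4$. By (F6), $R$ is spanned by an exceptional sphere $L$, which satisfies $h\cdot L<t_0$. By Gromov compactness there are finitely many such classes.

Let $t^*$ be the largest $t$ for which $A_t$ is nef. By the finiteness just shown, some exceptional sphere $L$ satisfies $A_{t^*}\cdot L=0$ and $\bar K\cdot L<0$. The class $A_{t^*}$ is non-zero, lies in $\cP$, and is orthogonal to $\bar L$. So $\bar L^2\leq0$, and Lemma \ref{lem:nonnegative} gives $\bar L^2=0$.

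The effective class $\bar L$ is orthogonal to all its components, so it is nef. Also $K\cdot\bar L=\bar K\cdot L<0$. By Lemma \ref{lem:nefnull}, it is a multiple of the class $F$ of a ruling. Since $F$ is orthogonal to the twigs, $[D]\cdot F=\Delta\cdot F=-K\cdot F=2$.
\end{proof}

\subsection{Models with $\dim V=1$}

\begin{proposition}\label{prop:rankone}
A model with twigs and $\dim V=1$ is of kind (III).
\end{proposition}

\begin{proof}
The line $V$ is positive definite. The projections $\bar B_j$ are non-zero effective classes, so they lie on one ray of $V$. In particular $H_2(X;\QQ)$ is spanned by spheres. In an irrational ruled manifold every sphere is orthogonal to the fiber class, so $X$ is rational. If $\ell$ is the total number of twig components, then $K^2=10-b_2=9-\ell$. Since $K=-\bar B-\Gamma$, we obtain
\begin{equation}\label{eq:noether}
\bar B^2=9-\ell-\Gamma^2.
\end{equation}

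In the dihedral type, this gives $\bar B^2=5$. If $r=1$, the components span a sublattice of finite index in a unimodular lattice, with determinant $\pm2^4\cdot5$. This is impossible, because $80$ is not a square. If $r\geq2$, then $B_i\cdot B_j=\bar B_i\cdot\bar B_j>0$ for all $i\neq j$, so $r=2$. The positive integers $\bar B_j^2=B_j^2+1$ have product $(\bar B_1\cdot\bar B_2)^2=1$. Then $\bar B^2=4$, again a contradiction.

So the model is of triangle type. By \eqref{eq:projection}, \eqref{eq:noether} and the table, $B^2=9-\sum c$, summed over the three twigs, where
\[c=d-\frac1d\ \text{ for a long twig},\qquad c=5-d-\frac3d<d-\frac1d\ \text{ for a short twig}.\]
Since $\sum1/d=1$, we get
\[B^2\geq10-\sum d,\]
with equality exactly when all three twigs are long. The right side equals $1$, $0$ and $-1$ for the three triples. Hence either $B^2\geq0$, or $B^2=-1$ and the twigs are long with determinants $(2,3,6)$.

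If $B^2\geq0$, perform $B^2$ successive toric blowups at double points lying on $B$. The proper transform of $B$ has square zero and meets the rest of the divisor in three points. By Lemma \ref{lem:nefnull}, its class is that of a ruling of height $3$.

In the remaining case, let $T$ be the twig of determinant $2$. Let $T_1',T_2'$ be the twig of determinant $3$, and let $T_1''$ be the component of the third twig which meets $B$. The class
\[F=T+2B+T_1'\]
is orthogonal to its three components, so it is nef with $F^2=0$. Also $K\cdot F=-2$. The only components meeting it are $T_2'$ and $T_1''$, with intersection numbers $1$ and $2$. So $F$ is the class of a ruling of height $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
By Lemma \ref{lem:model} and the subsequent blowdowns, we reach a model which has no twigs or is minimal. The first is of kind (I). The second is of kind (II) or (III), by Propositions \ref{prop:ranktwo} and \ref{prop:rankone}. Kind (I) is deformation K\"ahler by Theorem \ref{thm:known}(2). Kinds (II) and (III) are deformation K\"ahler by Theorem \ref{thm:height} and Lemma \ref{lem:operations}(3). Lemma \ref{lem:operations}(1) and (2) now apply.
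\end{proof}

\section{Proof of the main theorem and examples}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\lk^s=-\infty$, Theorem \ref{thm:dimension}(3) deforms the pair to one with negative adjoint area, and Theorem \ref{thm:known}(1) applies. If $\lk^s=0$, we use Theorem \ref{thm:zero}, since a big divisor is not negative definite. If $\lk^s=1$, bigness excludes the second case of Theorem \ref{thm:one}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
Let $D\subseteq X$ be the total transform of $C$ in a normal crossing resolution. It is connected, and it is big because it supports the pullback of $C$. If $\lk^s\leq1$, the pair is deformation K\"ahler by Theorem \ref{thm:main}.

Suppose instead that $C$ has a singular point $p$ of multiplicity $m\geq d-2$. Choose a tame $J$ which makes $C$ holomorphic and is integrable near its singular points. The proper transform of a general $J$-holomorphic line through $p$ is a sphere of square zero. Its intersection number with $D$ is $(d-m)+1\leq3$. So the pair is deformation K\"ahler by Lemma \ref{lem:perturb} and Theorem \ref{thm:height}.

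In either case, $D$ is holomorphic for a complex structure making $X$ a rational surface. Contract its exceptional components in the reverse order of their creation. The result is a rational surface with $b_2=1$, hence $\CC\PP^2$. It contains an algebraic curve with the same embedded resolution as $C$. Both copies of $\CC\PP^2$ are obtained from $X$ by collapsing each connected component of the exceptional divisor to a point. This gives the homeomorphism.
\end{proof}

We end with examples showing that the hypotheses are needed. In $T^2\times S^2$, let $\sigma$ and $F$ be the classes of the torus and the sphere, so that $K=-2\sigma$. A K\"ahler form deformation equivalent to a product form belongs to a $\CC\PP^1$-bundle over an elliptic curve, with fiber class $F$.

\begin{example}[Height $4$ and log general type]
Let $f:T^2\to S^2$ be a smooth map of degree one, for which $0,1,\infty$ are regular values with one preimage each. Let $D$ be the union of the graph of $f$ and the three tori $T^2\times\{0,1,\infty\}$. For a product form giving $T^2$ large area, $D$ is a connected symplectic divisor. It is big, and a general fiber is a ruling of height $4$. Here $P=K+[D]=2\sigma+F$, so $\lk^s=2$.

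If the pair were deformation K\"ahler, the three disjoint holomorphic sections would trivialize the bundle. The fourth section would then be a meromorphic function of degree one on an elliptic curve, which is impossible. This completes the proof of Theorem \ref{thm:height}.
\end{example}

\begin{example}[$\lk^s=1$ without bigness]
We use the braided tori of Fintushel--Stern \cite{FS}. Take a braid on $n\geq4$ strands in $S^2$ which is pseudo-Anosov and has connected closure $\beta\subseteq S^1\times S^2$. For a suitable product form, $D=S^1\times\beta$ is a symplectic torus in class $n\sigma$. Here $P=(n-2)\sigma$, so $\lk^s=1$.

If $D$ were holomorphic, it would be an unbranched multisection. The cross-ratios of its points would be holomorphic functions on a compact cover of the base, hence constant. A finite cover of the complement would then be the product of a torus and a punctured sphere. The fundamental group of this product has center of rank two. But the complement is the product of a circle and a hyperbolic $3$-manifold, and for its finite covers the center has rank one.
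\end{example}

\begin{example}[$\lk^s=0$ without bigness]
Let $D$ be the exceptional sphere in a blowup of the Kodaira--Thurston manifold. Then $\lk^s=0$, and the ambient manifold has $b_1=3$, so it is not K\"ahler.
\end{example}

\end{document}
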